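\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lem}{Lemma}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}

\newcommand{\M}{\operatorname{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\bo}{\overline{\omega}}
\newcommand{\ho}{\widehat{\omega}}

\begin{document}

\title[Deconfinement of holes on the face-centered cubic lattice]{Deconfinement of holes in dimer coverings of the face-centered cubic lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how the number of perfect matchings of a large face-centered cubic torus changes when two vertices are removed. This lattice is neither planar nor bipartite, and the reflection positivity argument used for the simple cubic lattice does not apply to it. We prove that the ratio of the two numbers stays bounded away from zero as the holes move apart, and becomes independent of their position. This establishes the deconfinement that Huse, Krauth, Moessner and Sondhi inferred from simulations in 2003. The result holds in every dimension $d\geq3$, and its proof also shows that the monomer density vanishes linearly at close packing. Our main tool is a form of graphical condensation which is valid for all graphs.
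\end{abstract}

\maketitle

\section{Introduction}

Let $\M(G)$ denote the number of perfect matchings of a graph $G$. In 1963 Fisher and Stephenson \cite{FS} proposed measuring the interaction of two holes (or monomers) $\al$ and $\be$ in a sea of dimers by the ratio
\begin{equation}
\om(\al,\be)=\frac{\M(G-\{\al,\be\})}{\M(G)}.
\label{eaa}
\end{equation}
They predicted that in the bulk of the square lattice, for holes of opposite colors, it decays like the inverse square root of the distance. This was proved in general by Dub\'edat \cite{Dub}. Ciucu \cite{C05}\cite{C09} showed that large classes of holes in lozenge tilings interact like electric charges in the plane. Exact formulas for ratios such as \eqref{eaa} have been central to this subject. One example is the product formula of Ciucu, Lai and Rohatgi \cite{CLR} for hexagons with a triad of bowties removed. It was proved by Kuo's graphical condensation \cite{Kuo}, applied to correlations in \cite{CF}, and generalized in \cite{Byun}.

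The triangular lattice, which is not bipartite, behaves differently. There the correlation tends to a positive constant \cite{FMS}\cite{BE}, so that two holes can be separated at a bounded cost. One says that the holes are {\it deconfined}. All the results mentioned so far depend on planarity.

In three dimensions, Huse, Krauth, Moessner and Sondhi \cite{HKMS} simulated a bipartite and a non-bipartite model, on the simple cubic and the face-centered cubic lattice. They concluded that both are deconfined, the first with a Coulomb interaction and the second with an exponentially small one. Deconfinement on $\Z^d$, $d\geq3$, was proved by Taggi \cite{Tag} using reflection positivity (see also \cite{SS}\cite{QT}). That method needs mirrors which cut the lattice only along edges perpendicular to them. No such mirror exists when every edge lies in a triangle, and to our knowledge the face-centered cubic case has remained open.

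In this paper we prove that holes are deconfined on the face-centered cubic lattice, in all dimensions $d\geq3$. The proof starts from the superposition of two matchings, as Kuo's does. On a general graph the condensation identity acquires an error term, and we show that this term, when summed suitably, is a mean square. Its sign gives a bound on the gradient of $\om$, which takes the place of the infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS}. The triangles of the lattice then supply two further estimates, which together make this bound strong enough.

Switching along alternating paths is a classical device \cite{HL}\cite{KRS}\cite{Kuo}, and products of two monomer correlations have been related to double-dimer loops before \cite{QT}\cite{HLRU}. Our last step, which plays a Fourier bound against the known value of the correlation at nearest neighbors, follows an idea of Kennedy, Lieb and Shastry \cite{KLS}.

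\section{Statement of main results}

Fix $d\geq3$. The {\it face-centered cubic lattice} $\Lambda$ consists of the points of $\Z^d$ with even coordinate sum. Two points are adjacent if their difference lies in
\[
S=\{\pm e_i\pm e_j:1\leq i<j\leq d\}.
\]
Each vertex has $D=2d(d-1)$ neighbors, and two adjacent vertices have $\lambda=4(d-2)$ common neighbors. For $d=3$ these numbers are $12$ and $4$.

For $n\geq2$, let $T_n$ be the torus $\Lambda/2n\Lambda$. It has $N=(2n)^d$ vertices, and it has perfect matchings, being a disjoint union of even cycles in any fixed direction of $S$. Translations and signed permutations of the coordinates act transitively on its oriented edges. Every triangle of $T_n$ lifts to a triangle of $\Lambda$.

We define the {\it correlation} of two holes and its {\it mean} by
\begin{equation}
\om_n(x)=\frac{\M(T_n-\{0,x\})}{\M(T_n)}\quad(x\neq0),\qquad \om_n(0)=0,\qquad
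\bo_n=\frac1N\sum_{x\in T_n}\om_n(x).
\label{eba}
\end{equation}
Our main result is the following.

\begin{theo}
\label{tba}
Let $d\geq3$. There are positive constants $c$ and $C$, depending only on $d$, such that for all sufficiently large $n$ we have $c\leq\bo_n\leq C$ and
\begin{equation}
\sum_{x\in T_n}|\om_n(x)-\bo_n|^{\frac{2d}{d-2}}\leq C.
\label{ebb}
\end{equation}
For $d=3$ one can take $c=1/1200$.
\end{theo}

\noindent\textsc{Remark 1.} By \eqref{ebb}, we have $\om_n(x)\geq c/2$ for all but a bounded number of vertices $x$. The functions $\om_n$ are also uniformly bounded, so they have subsequential pointwise limits $\om:\Lambda\to[0,\infty)$. By Fatou's lemma, each such limit satisfies
\[
\lim_{|x|\to\infty}\om(x)=\om_\infty\geq c
\]
for some constant $\om_\infty$. In terms of enumeration, $T_n$ has $\frac12N^2\bo_n\M(T_n)$ matchings that miss exactly two vertices, so this number has exact order $N^2\M(T_n)$.

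\medskip
Our second result concerns a gas of holes. For a finite simple graph $G$ and $z\geq0$, give each matching of $G$ the weight $z^X$, where $X$ is the number of uncovered vertices. Let $\M_z(G)$ be the total weight, so that $\M_0(G)=\M(G)$. By a {\it random matching} we mean one chosen with probability proportional to its weight. The {\it monomer density} $\rho=\rho_n(z)$ is the probability that a given vertex of $T_n$ is uncovered.

\begin{theo}
\label{tbb}
Let $d\geq3$. There are positive constants $c'$, $C'$ and $z_0$, depending only on $d$, such that for all sufficiently large $n$ and all $0\leq z\leq z_0$ we have
\begin{equation}
c'z\tanh(c'Nz)\leq\rho_n(z)\leq C'z.
\label{ebc}
\end{equation}
\end{theo}

\noindent\textsc{Remark 2.} The polynomial $\M_z(T_n)$ is even in $z$, and $\rho_n(z)$ is $z$ times the derivative of $\frac1N\log\M_z(T_n)$. Thus \eqref{ebc} says that the limiting free energy has a corner at $z=0$.

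\medskip
To state the identity behind both theorems, let $G$ be any finite simple graph with $\M_z(G)>0$. For a set $U$ of vertices put $\om(U)=\M_z(G-U)/\M_z(G)$, and set $\om(\al,\al)=0$. If $\al\be$ is an edge, then $\om(\al,\be)$ is the probability that it belongs to a random matching.

Let $M_1$ and $M_2$ be independent random matchings. The components of their symmetric difference are even cycles and paths with at least one edge; we call them {\it strands}. A {\it flow} is a real function $h$ on ordered pairs of vertices which satisfies $h(\be,\al)=-h(\al,\be)$ and vanishes on non-adjacent pairs. Given a strand $\Gamma$, color its vertices alternately black and white, and let $h(\Gamma)$ be the sum of $h$ over its edges, each oriented from black to white. This is well defined up to sign.

\begin{theo}
\label{tbc}
For every flow $h$ on $G$ we have
\begin{multline}
\sum_{\al,\be,\ga,\de}h(\al,\be)h(\ga,\de)\,\om(\al,\ga)\om(\be,\de)+\E\sum_\Gamma h(\Gamma)^2\\
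=\sum_{\al,\be}h(\al,\be)^2\,\om(\al,\be)\bigl(1-2\om(\al,\be)\bigr),
\label{ebd}
\end{multline}
where $\Gamma$ runs over the strands of $(M_1,M_2)$.
\end{theo}

\section{Condensation on an arbitrary graph}

In this section we prove Theorem \ref{tbc}. Let $(\al,\be)$ and $(\ga,\de)$ be oriented edges. If they lie on the same strand, let $\varepsilon=\varepsilon(\al,\be;\ga,\de)$ be $1$ or $-1$ according as $\al$ and $\ga$ have the same color or not. Otherwise let $\varepsilon=0$.

\begin{lem}
\label{tca}
If $\al\be$ and $\ga\de$ are distinct edges, then
\begin{equation}
\tfrac12\,\E\,\varepsilon=\om(\al,\de)\om(\be,\ga)-\om(\al,\ga)\om(\be,\de).
\label{eca}
\end{equation}
\end{lem}

\begin{proof}
Both sides change sign when either edge is reversed. So if the edges share a vertex, we may assume that $\al=\ga$. They then lie on the same strand precisely when one is in $M_1$ and the other in $M_2$, and both sides equal $\om(\al,\be)\om(\al,\de)$.

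Suppose now that $F=\{\al,\be,\ga,\de\}$ has four elements. For $U\subseteq F$, the product
\[
[U]:=\M_z(G-U)\,\M_z(G-(F\setminus U))
\]
is a weighted count of pairs of matchings. Group these pairs according to their superposition $H$. This is a multigraph of maximum degree at most two, without odd cycles, in which the vertices of $F$ have degree at most one. The weight of a pair depends only on $H$.

Call $U$ {\it compatible} with $H$ if the following holds: whenever two vertices of $F$ are joined by a path of $H$, they are separated by $U$ if and only if this path has even length. If $U$ is not compatible with $H$, no pair counted by $[U]$ has superposition $H$. If it is, there are $2^\nu$ such pairs, where $\nu$ is the number of components of $H$ that avoid $F$ and are neither isolated vertices nor doubled edges.

We compute the contribution of $H$ to $[\{\al,\de\}]-[\{\al,\ga\}]$. If no path of $H$ joins $\{\al,\be\}$ to $\{\ga,\de\}$, then $\{\al,\de\}$ is compatible if and only if $\{\al,\ga\}$ is, and the contribution is zero.

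Otherwise, adding the edges $\al\be$ and $\ga\de$ to $H$ creates a path or cycle $\Gamma$ containing both. If $\Gamma$ is an odd cycle, then $H$ has two paths between $\{\al,\be\}$ and $\{\ga,\de\}$, of different parities. In this case none of the sets $\{\al,\de\}$, $\{\al,\ga\}$, $\{\al,\be\}$ and $F$ is compatible.

In the remaining case $\Gamma$ can be properly $2$-colored. Exactly one of $\{\al,\de\}$ and $\{\al,\ga\}$ is compatible, namely the first if $\al$ and $\ga$ have the same color, and the second if not. Also, exactly one of $F$ and $\{\al,\be\}$ is compatible, according to the parity of the joining paths. Add $\al\be$ and $\ga\de$ to the first matching of each pair counted by $[F]$. For each pair counted by $[\{\al,\be\}]$, add $\al\be$ to the first matching and $\ga\de$ to the second. As $H$ varies over this case, we obtain, once each and with the correct weight, all pairs $(M_1,M_2)$ for which $\al\be\in M_1$ and the two edges lie on one strand. Therefore
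\[
[\{\al,\de\}]-[\{\al,\ga\}]=\M_z(G)^2\;\E\bigl(\varepsilon\,\mathbf 1_{\al\be\in M_1}\bigr).
\]
By the symmetry between $M_1$ and $M_2$, this is \eqref{eca}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tbc}]
Expanding the squares gives
\[
\sum_\Gamma h(\Gamma)^2=\frac14\sum_{\al,\be,\ga,\de}h(\al,\be)h(\ga,\de)\,\varepsilon(\al,\be;\ga,\de).
\]
Take expectations and substitute \eqref{eca}. By the antisymmetry of $h$, the two terms of \eqref{eca} contribute equally, and together they give the negative of the first sum in \eqref{ebd}.

It remains to correct the terms in which the two edges coincide. For $(\ga,\de)=(\al,\be)$ and $p=\om(\al,\be)$ we have $\frac12\E\,\varepsilon=p(1-p)$, which exceeds the right hand side of \eqref{eca} by $p(1-2p)$. The terms with $(\ga,\de)=(\be,\al)$ need the same correction. These corrections add up to the right hand side of \eqref{ebd}.
\end{proof}

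\section{Reversible edges}

From now on $G=T_n$ and $z\geq0$ is arbitrary. We write $\om(x)=\om(0,x)$ and denote its mean by $\bo$, so that for $z=0$ we recover \eqref{eba}. Every edge is occupied with probability
\[
p=\frac{1-\rho}{D}.
\]
Fix an edge $\be\ga$, let $K$ be the set of the $\lambda$ common neighbors of its endpoints, and define
\begin{equation}
q=\sum_{\al,\de\in K,\ \al\neq\de}\om(\{\al,\be,\ga,\de\}).
\label{eda}
\end{equation}
By symmetry, $q$ does not depend on the edge. The summand is the probability that a random matching contains $\al\be$ and $\ga\de$. Summing first over $\al$, we get
\begin{equation}
0\leq q\leq\lambda p\leq\frac\lambda D\leq\frac13.
\label{edb}
\end{equation}

Write the characters of $T_n$ as $x\mapsto e^{i\theta\cdot x}$, and let $\langle f\rangle$ denote the average of $f(\theta)$ over all $N$ of them. The Fourier transform $\ho(\theta)=\sum_x\om(x)e^{-i\theta\cdot x}$ is real, because $\om$ is even. With $c_i=\cos\theta_i$, put
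\begin{equation}
u=\sum_{i<j}c_ic_j,\qquad
W=\sum_i(1-c_i^2)\Bigl(\sum_{j\neq i}c_j\Bigr)^2,\qquad
W'=\sum_{i\neq j}(1-c_i^2)c_j^2.
\label{edc}
\end{equation}

\begin{prop}
\label{tda}
We have $\sum_x(\om(x+s)-\om(x-s))^2\leq2/D$ for each $s\in S$, and
\begin{equation}
\langle W'\ho^2\rangle\leq\frac18\Bigl(1-\frac2D\Bigr),\qquad
\langle W\ho^2\rangle\leq\frac18\Bigl(1-\frac2D-q\Bigr).
\label{edd}
\end{equation}
\end{prop}

The gain of $q$ in the last inequality comes from the following lemma. Let $\Gamma$ be a path or an even cycle with consecutive vertices $v_0,v_1,\dotsc$. Regarding its steps as elements of $S$, set
\[
P(\Gamma)=\sum_j(-1)^j(v_{j+1}-v_j)\in\Z^d,
\]
which is well defined up to sign.

\begin{lem}
\label{tdb}
The strands of $(M_1,M_2)$ satisfy $\E\sum_\Gamma|P(\Gamma)|^2\geq2DNpq$.
\end{lem}

\begin{proof}
Call the edge $v_jv_{j+1}$ of $\Gamma$ {\it reversible} if it is not an end edge of a path, $v_{j-1}$ is adjacent to $v_{j+1}$, and $v_j$ is adjacent to $v_{j+2}$. Let $t(\Gamma)$ be the number of reversible edges. By \eqref{eda}, a given edge of $T_n$ is a reversible edge of a strand with probability $2pq$. Hence $\E\sum_\Gamma t(\Gamma)=DNpq$.

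A given even cycle with vertex set $U$ is a strand with probability $2\om(U)^2$, and a given path with vertex set $U$ is a strand with probability $2z^2\om(U)^2$. These probabilities depend only on $U$. So it is enough to show that $|P|^2$ is on average at least $2t$, the average being taken over all orderings of a fixed set $U$ that form a path, or over all those that form an even cycle.

Split the positions $j$ of the edges into four classes, so that two positions in the same class are at distance at least three. For paths, use the residues modulo $4$. For cycles, write the length as a sum of $3$'s and $4$'s, and label the corresponding blocks $123$ or $1234$.

Fix a class. If the edge in position $j$ is reversible, interchanging $v_j$ and $v_{j+1}$ gives another ordering of the same kind, in which position $j$ is again reversible. Three consecutive steps $s,s',s''$ become $s+s',-s',s'+s''$, so $P$ changes by $\pm4s'$. Interchanges at different positions of the class alter disjoint sets of steps, and do not affect each other's availability. On each orbit of these interchanges we thus have $P=P_0+2\sum_j\pm s_j$, where the signs are independent and uniform, and $j$ runs over the reversible positions of the class. As $|s_j|^2=2$, the average of $|P|^2$ over the orbit is at least $8$ times the number of these positions. Averaging over the four classes completes the proof.
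\end{proof}

\begin{proof}[Proof of Proposition \ref{tda}]
Let $k$ be an odd function on $S$, and apply Theorem \ref{tbc} to the flow $h(\al,\al+s)=k(s)$. After division by $N$ we obtain
\begin{equation}
\sum_x\Bigl(\sum_{s\in S}k(s)\om(x+s)\Bigr)^2+\frac1N\,\E\sum_\Gamma h(\Gamma)^2=p(1-2p)\sum_{s\in S}k(s)^2.
\label{ede}
\end{equation}
By Parseval's identity, the first term is $\langle|\widehat k|^2\ho^2\rangle$.

Taking $k=\mathbf 1_s-\mathbf 1_{-s}$ gives
\[
\sum_x(\om(x+s)-\om(x-s))^2=\langle4\sin^2(\theta\cdot s)\,\ho^2\rangle\leq2p(1-2p),
\]
which implies the first assertion. Summing over $s$ and using $\sum_{s\in S}\sin^2(\theta\cdot s)=4W'$, we get $16\langle W'\ho^2\rangle\leq2Dp(1-2p)$.

Next let $k(s)$ be the $i$th coordinate of $s$, so that $|\widehat k|^2=16(1-c_i^2)(\sum_{j\neq i}c_j)^2$. Summing \eqref{ede} over $i$ and using Lemma \ref{tdb}, we get $16\langle W\ho^2\rangle\leq2Dp(1-2p-q)$. By \eqref{edb}, both bounds increase with $p$ on $[0,1/D]$, and \eqref{edd} follows.
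\end{proof}

\section{Holes at distance two}

If $q$ is large, Proposition \ref{tda} gives a good upper bound. We now show that if $q$ is small, the correlation of two holes at distance two must be large.

\begin{prop}
\label{tea}
We have
\begin{equation}
\langle u\,\ho\rangle=\frac{1-\rho}4,\qquad
\langle u^2\ho\rangle\geq\frac{2\lambda-Dq-(D+2)\lambda\rho}{16}.
\label{eea}
\end{equation}
\end{prop}

\begin{proof}
Since $\sum_{s\in S}e^{i\theta\cdot s}=4u$, we have $4\langle u\,\ho\rangle=\sum_s\om(s)=Dp$. Similarly,
\[
16\langle u^2\ho\rangle=\sum_{s,s'\in S}\om(s+s')=D\sum_{\al}\om(\al,\ga),
\]
where $\be\ga$ is the edge fixed in Section 4 and $\al$ runs over the neighbors of $\be$.

The vertices $\al\in K$ contribute $\lambda p$ to the last sum. For $\al\notin K\cup\{\ga\}$, counting only those matchings of $T_n-\{\al,\ga\}$ in which $\be$ is matched into $K$ gives
\[
\om(\al,\ga)\geq\sum_{\de\in K}\om(\{\al,\be,\ga,\de\}).
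\]
On the other hand, fix $\de\in K$ and sum $\om(\{\al,\be,\ga,\de\})$ over all neighbors $\al\neq\ga,\de$ of $\be$. The result is the probability that $\ga\de$ is occupied and $\be$ is covered, which is at least $p-\rho$. The terms with $\al\in K$, summed over $\de$, add up to $q$. Therefore
\[
\sum_\al\om(\al,\ga)\geq\lambda p+\lambda(p-\rho)-q.
\]
Substituting $Dp=1-\rho$ gives \eqref{eea}.
\end{proof}

\section{Dependence on the position of the holes}

In this section $C$ denotes constants that depend only on $d$. Put $d^*=2d/(d-2)$. Write $\om=m+r$, where $m(x)\geq0$ is the average of $\om$ over the coset $x+2T_n$. We regard $m$ also as a function on the group $Q=T_n/2T_n=\Lambda/2\Lambda$, which has $2^d$ elements.

\begin{prop}
\label{tfa}
For all $n\geq2$, $z\geq0$ and $x,y\in T_n$ we have
\begin{equation}
\|r\|_{d^*}\leq C,\qquad m(x)\leq C,\qquad|m(x)^2-m(y)^2|\leq CN^{-1/d^*}.
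\label{efa}
\end{equation}
\end{prop}

\begin{proof}
The set $S$ contains a basis $s_1,\dotsc,s_d$ of $\Lambda$. Each coset of $2T_n$, with the steps $2s_i$, is a copy of the standard torus $(\Z/n\Z)^d$. On this torus, functions $f$ of mean zero satisfy the Sobolev inequality $\|f\|_{d^*}\leq C\|\nabla f\|_2$, with $C$ independent of $n$. (It follows from the continuous inequality by multilinear interpolation.) The first assertion of Proposition \ref{tda} thus gives $\|r\|_{d^*}\leq C$. By H\"older's inequality, $\|r\|_2^2\leq CN^{2/d}$.

Join two elements of $Q$ if they differ by the class of some $s\in S$. The only elements of $S$ in this class are $s$ and $-s$. Let $g$ be a flow on $Q$ with $|g|\leq2$, and lift it to a flow $h$ on $T_n$. We substitute $\om=m+r$ in the first sum of \eqref{ebd}.

The mixed terms vanish. Indeed, for fixed $\al$, $\be$ and $\de-\ga$, the factors involving $h$ and $m$ depend only on the coset of $\ga$, and $r$ sums to zero over each coset. The term with two factors $r$ is at most $CN\|r\|_2^2$ in absolute value, by the Cauchy--Schwarz inequality. The term with two factors $m$ equals $(2N/2^d)^2\,\mathcal Q(g)$, where
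\[
\mathcal Q(g)=\sum_{\al,\be,\ga,\de\in Q}g(\al,\be)g(\ga,\de)\,m(\al-\ga)\,m(\be-\de).
\]
As the right hand side of \eqref{ebd} is at most $CN$, we conclude that
\begin{equation}
\mathcal Q(g)\leq CN^{-1+2/d}=CN^{-2/d^*}.
\label{efb}
\end{equation}

Let $m_0=m(0)$, and let $m_1$ be the common value of $m$ on $S$. Both are bounded, since $\om(0)=0$, $\om(s)\leq1/D$ and $|r|\leq C$. If $g$ is the unit flow around a triangle, then $\mathcal Q(g)=6(m_0-m_1)^2$. Hence \eqref{efb} gives $|m_0^2-m_1^2|\leq CN^{-1/d^*}$.

Now let $g$ be the unit flow along the edge $(0,s)$, plus or minus the unit flow along $(x,x+s)$. Then
\[
\mathcal Q(g)=4(m_0^2-m_1^2)\pm4\bigl(m(x)^2-m(x+s)^2\bigr).
\]
Using \eqref{efb} for both signs, we get $|m(x)^2-m(x+s)^2|\leq CN^{-1/d^*}$. As $Q$ is connected and $m_0$ is bounded, the last two inequalities in \eqref{efa} follow.
\end{proof}

\section{The case $d=3$}

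The lower bound in Theorem \ref{tba} will follow from the next proposition, which we prove in this section for $d=3$ and in the next one for $d\geq4$.

\begin{prop}
\label{tga}
There are positive constants $c_0$ and $C_0$, depending only on $d$, such that for all sufficiently large $n$ and all $z\geq0$ we have $\bo\geq c_0-C_0\rho$. For $d=3$ one can take $c_0=0.00089$.
\end{prop}

We write $\int f$ for the mean of $f(\theta)$ over $[0,2\pi]^d$. For $d=3$ we have $-1\leq u\leq3$, with $u=3$ only at the trivial character. Define
\[
\Psi=\frac{3u(1+u)^2}{4(3-u)}\quad\text{if }0\leq u<3,\qquad\qquad\Psi=\frac{|u|}2\quad\text{if }u<0.
\]
The following estimates are verified in Section 10.

\begin{lem}
\label{tgb}
Let $d=3$. Then $(u+u^2)^2\leq\Psi W$ whenever $u<3$, and $\int\Psi<3.83$.
\end{lem}

Let $I_n$ be $1/N$ times the sum of $\Psi$ over the non-trivial characters. The function $\Psi$ is continuous except at the trivial character, near which it is $O(|\theta|^{-2})$. The characters within distance $\epsilon$ of it therefore contribute $O(\epsilon)$ to $I_n$, uniformly in $n$. It follows that $I_n\to\int\Psi$.

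Since $D=12$ and $\lambda=4$, Propositions \ref{tea} and \ref{tda} give
\[
\langle(u+u^2)\ho\rangle\geq\frac34(1-q)-\frac{15}4\rho,\qquad
\langle W\ho^2\rangle\leq\frac{5-6q}{48}\leq\frac9{64}(1-q)^2.
\]
The last inequality is equivalent to $(1-3q)(7-9q)\geq0$, which holds by \eqref{edb}.

The trivial character contributes $12\,\bo$ to $\langle(u+u^2)\ho\rangle$. By Lemma \ref{tgb} and the Cauchy--Schwarz inequality, all the others together contribute at most $\sqrt{I_n\langle W\ho^2\rangle}$. Once $n$ is so large that $I_n<3.83$, we obtain, using $q\leq1/3$ again,
\[
12\,\bo\geq(1-q)\Bigl(\frac34-\frac38\sqrt{3.83}\Bigr)-\frac{15}4\rho
\geq\frac12-\frac{\sqrt{3.83}}4-\frac{15}4\rho
\geq0.0107-\frac{15}4\rho.
\]
This proves Proposition \ref{tga} for $d=3$.\hfill$\square$

\section{The case $d\geq4$}

In higher dimensions $W$ has more zeros, and we use $W+\frac13W'$ in its place. Set
\[
\mu=\frac{3d}8,\qquad\sigma=\sum_i(1-c_i^2),\qquad
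\Phi=\frac1\sigma\Bigl(\frac58\,u(u+\mu)^2+\frac{21}{1024}\,d^3\Bigr),
\]
\[
a=\frac{11d-16}{32},\qquad b=\frac{2d^2-5d+4}{12d(d-1)}.
\]
The next lemma is also verified in Section 10.

\begin{lem}
\label{tha}
Let $d\geq4$. Then $\Phi\geq0$ and $u^2(u+\mu)^2\leq\Phi\,(W+\frac13W')$ whenever $\sigma>0$. Moreover, $\int\Phi<a^2/b$.
\end{lem}

Put $y=\lambda-Dq$, which is non-negative by \eqref{edb}. Propositions \ref{tea} and \ref{tda} give
\[
\langle u(u+\mu)\ho\rangle\geq a+\frac y{16}-C\rho,\qquad
\Bigl\langle\bigl(W+\tfrac13W'\bigr)\ho^2\Bigr\rangle\leq b+\frac y{8D}\leq\frac b{a^2}\Bigl(a+\frac y{16}\Bigr)^2,
\]
where $C$ depends only on $d$. The last inequality holds because $Db=(2d^2-5d+4)/6\geq a$.

There are $2^{d-1}$ characters with $\sigma=0$. Since $\om\geq0$, we have $|\ho|\leq N\bo$, so these characters contribute at most $C\bo$ to $\langle u(u+\mu)\ho\rangle$. Let $J_n$ be $1/N$ times the sum of $\Phi$ over the remaining characters. As in Section 7, $J_n\to\int\Phi$. By Lemma \ref{tha}, there is a constant $\kappa<1$ with $\sqrt{J_nb}\leq\kappa a$ for all large $n$. The Cauchy--Schwarz inequality now yields
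\[
C\,\bo\geq(1-\kappa)\Bigl(a+\frac y{16}\Bigr)-C\rho\geq(1-\kappa)a-C\rho.
\]
This completes the proof of Proposition \ref{tga}.\hfill$\square$

\section{Proof of Theorems \ref{tba} and \ref{tbb}}

Take $z=0$ first, so that $\rho=0$. Proposition \ref{tga} gives $\bo_n\geq c_0$ for large $n$, and for $d=3$ we have $c_0>1/1200$. Since $\bo_n$ is the mean of $m$, Proposition \ref{tfa} gives $\bo_n\leq C$.

Let $m^*$ be the maximum of $m$, so that $m^*\geq c_0$. By \eqref{efa},
\[
0\leq m^*-m(x)=\frac{(m^*)^2-m(x)^2}{m^*+m(x)}\leq\frac C{c_0}N^{-1/d^*}.
\]
It follows that $\|m-\bo_n\|_{d^*}$ is bounded. As $\|r\|_{d^*}$ is bounded too, we obtain \eqref{ebb}. This proves Theorem \ref{tba}.

\medskip
For Theorem \ref{tbb}, put $Z(z)=\M_z(T_n)$. Differentiating twice marks an ordered pair of uncovered vertices, so
\begin{equation}
Z''=N^2\,\bo\,Z,
\label{eia}
\end{equation}
where $\bo$ now depends on $z$. The number $X$ of uncovered vertices is even, and hence $X^2\leq2X(X-1)$. Therefore
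\[
(N\rho)^2=(\E X)^2\leq2\,\E\,X(X-1)=2z^2N^2\bo.
\]
By Proposition \ref{tfa}, $\bo$ is bounded uniformly in $n$ and $z$. This gives $\rho\leq C'z$.

Choose $z_0$ with $C_0C'z_0\leq c_0/2$, and put $c'=\sqrt{c_0/2}$. By Proposition \ref{tga} and \eqref{eia}, we have $Z''\geq(c'N)^2Z$ on $[0,z_0]$ for all large $n$. With $Y=\cosh(c'Nz)$, the function $Z'Y-ZY'$ is thus non-decreasing on this interval. It vanishes at $0$, because $Z$ is even. Consequently $Z'/Z\geq c'N\tanh(c'Nz)$. Since $\rho=zZ'/(NZ)$, this is the lower bound in \eqref{ebc}.\hfill$\square$

\section{Verifying the estimates in Lemmas \ref{tgb} and \ref{tha}}

\begin{proof}[Proof of Lemma \ref{tgb}]
In the sums below, $\{i,j,k\}=\{1,2,3\}$. Expanding both sides shows that
\[
W=\frac43u(3-u)+\sum_i\Bigl(1-\frac{c_i^2}3\Bigr)(c_j-c_k)^2.
\]
Thus $W\geq\frac43u(3-u)$, which gives the pointwise bound for $u\geq0$.

For $u<0$, put $e=c_1+c_2+c_3$ and $v=e+c_1c_2c_3$. Then $(1-c_i^2)(c_j+c_k)=v-(1+u)c_i$. Since $0\leq1-c_i^2\leq1$, we get
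\[
W\geq\sum_i\bigl(v-(1+u)c_i\bigr)^2\geq(1+u)^2\sum_i\Bigl(c_i-\frac e3\Bigr)^2
=(1+u)^2\Bigl(\frac23e^2-2u\Bigr).
\]
Hence $W\geq2|u|(1+u)^2$, as required.

To estimate the integral, consider
\[
f=\frac{u(1+u)^2}{3-u}=\frac{48}{3-u}-16-5u-u^2.
\]
We have $\int u=0$ and $\int u^2=3/4$. By Watson's evaluation \cite{Wat},
\[
\int\frac1{3-u}=\frac{3\,\Gamma(1/3)^6}{2^{14/3}\pi^4}=0.448220\ldots,
\]
where $\Gamma$ is the gamma function. Therefore $\int f<4.7647$.

For $u\geq0$ we have $\Psi=\frac34f$. For $-1\leq u<0$ we have $|u|(1+u)^2\leq4/27$, and hence $-\frac34f\leq1/27$. So in all cases
\[
\Psi\leq\frac34f+\frac12\max(-u,0)+\frac1{27}.
\]
Finally, $\int\max(-u,0)=\frac12\int|u|\leq\sqrt3/4$. Altogether,
\[
\int\Psi<3.5736+0.2166+0.0371<3.83.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{tha}]
Put $e=\sum_ic_i$ and $R=\sum_ic_i^2$, so that $2u=e^2-R$ and $\sigma=d-R$. Define $t\geq0$ by $\sigma t^2=\sum_i(1-c_i^2)c_i^2$. Chebyshev's sum inequality gives $t^2\leq R/d\leq R/4$. We have $W'=\sigma(R-t^2)$, and the triangle inequality in $\ell^2$ with weights $1-c_i^2$ gives $W\geq\sigma(|e|-t)^2$. Thus
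\begin{equation}
W+\tfrac13W'\geq\sigma\Bigl((|e|-t)^2+\frac R4\Bigr).
\label{eja}
\end{equation}

Suppose $u>0$, and put $w=\sqrt R/2$. Then $|e|>2w$ and $w\geq t$. Also,
\[
(|e|-w)^2+w^2-\tfrac45(e^2-4w^2)=\tfrac15\bigl((|e|-5w)^2+w^2\bigr)\geq0.
\]
So \eqref{eja} gives $W+\frac13W'\geq\frac85\sigma u$, and the pointwise bound follows.

Suppose $u\leq0$. Then $|u|\leq R/2\leq d/2$, and \eqref{eja} gives $W+\frac13W'\geq\frac12\sigma|u|$. On $[-d/2,0]$ the function $|u|(u+\mu)^2$ has maximum $d^3/128$, attained at $-\mu/3$ and at $-d/2$. Hence $\sigma\Phi\geq2|u|(u+\mu)^2$, and the pointwise bound follows again.

For the integral, we first average over the signs of the $c_i$, which leaves $\sigma$ unchanged. This replaces $u$, $u^2$ and $u^3$ by
\[
0,\qquad\sum_{i<j}c_i^2c_j^2\leq\binom d2\tau^2,\qquad6\sum_{i<j<k}c_i^2c_j^2c_k^2\leq6\binom d3\tau^3,
\]
where $\tau=R/d$ and we used Maclaurin's inequality. Let
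\[
g_d=\int\Bigl(1-\frac1d\sum_i\cos\theta_i\Bigr)^{-1}
\]
be the expected number of visits of simple random walk on $\Z^d$ to its starting point. We have $\sigma=d(1-\tau)$, $\int(1-\tau)^{-1}=2g_d$, $\int\tau=1/2$ and $\int\tau^2\geq1/4$. It follows that
\[
\int\frac1\sigma=\frac{2g_d}d,\qquad
\int\frac{\tau^2}\sigma=\frac2d\Bigl(g_d-\frac34\Bigr),\qquad
\int\frac{\tau^3}\sigma\leq\frac2d\Bigl(g_d-\frac78\Bigr).
\]
Therefore
\[
\int\Phi\leq\frac54(d-1)(d-2)\Bigl(g_d-\frac78\Bigr)+\frac{15}{32}d(d-1)\Bigl(g_d-\frac34\Bigr)+\frac{21}{512}d^2g_d.
\]

The values $g_4=1.2394\ldots$, $g_5=1.1563\ldots$ and $g_6=1.1169\ldots$ are classical (see \cite[Section 5.9]{Fin}). Moreover, $g_{d+1}\leq g_d$ by the convexity of $1/x$, as a mean of $d+1$ cosines is the average of the means of $d$ of them.

For $d=4$ we get $\int\Phi<6.4$, while $a^2/b>6.8$. For $d=5$ we get $\int\Phi<9.4$, while $a^2/b>12$. For $d\geq6$ we use $g_d<9/8$ and $b<1/6$ to obtain
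\[
\int\Phi<0.54d^2-1.11d+0.63<0.70d^2-2.07d+1.5<6a^2<\frac{a^2}b.\qedhere
\]
\end{proof}

\section{Concluding remarks}

We have shown that two holes in a dimer covering of the face-centered cubic lattice can be separated at a bounded cost, in every dimension $d\geq3$. In the planar work \cite{CLR}, condensation gives a recurrence from which ratios of matching counts are found exactly. Here it gives only an inequality, but one that needs neither planarity, nor a bipartition, nor reflection positivity. In particular, identity \eqref{ede} holds, with the obvious change for unequal edge probabilities, on every finite abelian Cayley graph with a perfect matching.

Part of the picture in \cite{HKMS} remains unproved. It predicts that the correlation approaches its limit exponentially fast, whereas \eqref{ebb} is too weak to exclude a Coulomb tail. We also have not shown that $\om_n$ converges along the full sequence of tori, and we have made no attempt to optimize the constants. It would be interesting to prove that holes of arbitrary shape decouple at large distances on this lattice, and to decide whether holes are deconfined on every connected, locally finite Cayley graph of $\Z^d$ with $d\geq3$.

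\end{document}
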